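\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\od}{\mathrm{odd}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\tors}{tors}

\title[Homology growth and $L^2$-torsion of inner amenable groups]{Vanishing of homology growth, torsion growth and $L^2$-torsion for inner amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

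\begin{abstract}
Tucker-Drob recently proved that all $\ell^2$-Betti numbers of an inner amenable group $G$ vanish. We prove a stronger, topological statement: every free cocompact $G$-complex maps equivariantly to a complex with amenable stabilizers and arbitrarily small covolume. This extends his theorem to general coefficients, in any characteristic. Under the usual finiteness assumptions, we deduce that mod $p$ homology growth and torsion homology growth vanish in every degree along every Farber sequence, which answers a question of Uschold. We also show that the $L^2$-torsion vanishes when $G$ is sofic and has a finite classifying space. All results hold for groups with an inner amenable commensurated subgroup. In particular, we settle for sofic groups L\"uck's problem on the $L^2$-torsion of groups with an infinite amenable normal subgroup.
\end{abstract}

\maketitle

\section{Introduction}

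All groups are countable. A \emph{mean} on a set is a finitely additive probability measure defined on all subsets. It is \emph{diffuse} if points have mass zero. A group is \emph{inner amenable} if it carries a diffuse conjugation-invariant mean; this is equivalent to the definition by finite sets used in \cite{TD26}. Examples are infinite amenable groups, groups with infinite centre, Baumslag--Solitar groups and Thompson's group $F$.

A sequence $(\Gamma_i)$ of finite-index subgroups of $G$ is a \emph{Farber sequence} if, for every $g\neq1$, the proportion of points of $\Gamma_i\backslash G$ fixed by $g$ tends to $0$. Decreasing chains of finite-index normal subgroups with trivial intersection are examples.

\subsection*{Previously known results}

\emph{$\ell^2$-Betti numbers.} Tucker-Drob \cite{TD26} proved that $\beta_n^{(2)}(G)=0$ for every inner amenable group $G$ and every $n$. The amenable case is due to Cheeger and Gromov \cite{CG}, and the case $n=1$ to Chifan, Sinclair and Udrea \cite{CSU} and to Ozawa.

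\emph{Homology growth.} For general inner amenable groups, the results in positive characteristic and for torsion concern degree one. Tucker-Drob \cite{TD20} proved that these groups have fixed price one. Uschold \cite[Corollary~1.3]{Us} proved that $\dim_kH_1(\Gamma_i;k)$ and $\log|\tors H_1(\Gamma_i;\Z)|$ are $o([G:\Gamma_i])$ along Farber sequences, for every field $k$, when $G$ is finitely presented, virtually torsion-free and inner amenable. He asked whether this holds in higher degrees \cite[Question~1.5]{Us} and confirmed it for right-angled Artin groups. Vanishing in higher degrees was also known for amenable groups, and for groups with an infinite normal subgroup that is elementary amenable or has the cheap rebuilding property; see \cite{Lu13,KKN,ABFG,LLMSU} for the precise hypotheses.

\emph{$L^2$-torsion.} Let $G$ have a finite classifying space. Li and Thom \cite{LT} proved that $\rho^{(2)}(G)=0$ if $G$ is nontrivial and amenable. Wegner \cite{We} proved it if $G$ satisfies the determinant conjecture and has an infinite \emph{elementary} amenable normal subgroup. The case of an arbitrary infinite amenable normal subgroup is listed as open in \cite[\S9.1]{KKL}; compare \cite[Conjecture~11.3]{Lu02}.

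The vanishing of all $\ell^2$-Betti numbers does not imply these other vanishing statements. A right-angled Artin group of Avramidi, Okun and Schreve \cite{AOS} is $\ell^2$-acyclic but has positive mod~$2$ homology growth and positive torsion growth. Closed hyperbolic $3$-manifolds are $\ell^2$-acyclic and have nonzero $L^2$-torsion.

\subsection*{New results}

A subgroup $H\le G$ is \emph{commensurated} if $[H:H\cap gHg^{-1}]<\infty$ for all $g\in G$. Our standing hypothesis is:
\begin{equation}\tag{$*$}
G\text{ has a commensurated subgroup $H$ that is inner amenable.}
\end{equation}
It holds if $G$ is inner amenable, and also if $G$ has an infinite amenable normal subgroup. A $G$-CW complex is \emph{cocompact} if it has finitely many orbits of cells. We put $1/\infty=0$.

\begin{mainthm}\label{A}
Let $G$ satisfy $(*)$, let $X$ be a free cocompact $G$-CW complex, and let $\varepsilon>0$. There is a $G$-map from $X$ to a cocompact $G$-CW complex $Z$ whose cell stabilizers $G_\sigma$ are finitely generated and amenable and satisfy
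\[
\sum_{\sigma\in G\backslash\mathrm{cells}(Z)}\frac1{|G_\sigma|}<\varepsilon .
\]
\end{mainthm}

A \emph{dimension function} on a ring $R$ is an isomorphism invariant $\dim V\in[0,\infty]$ of left $R$-modules that vanishes on $0$, is additive on short exact sequences, and equals the supremum of its values on the finitely generated submodules of $V$.

\begin{mainthm}\label{B}
Let $G$ satisfy $(*)$, let $R$ be a ring with a dimension function, let $M$ be an $R$-$\Z G$-bimodule, and let $n\ge0$. Suppose there is $c<\infty$ such that $\dim H_q(A;M)\le c/|A|$ for all $q\le n$ and all nontrivial finitely generated amenable subgroups $A\le G$. Then $\dim H_n(G;M)=0$. In particular, for every $n\geq 0$:
\begin{enumerate}
\item $\beta_n^{(2)}(G)=0$;
\item $H_n(G;\cD)=0$ for every field $k$ and every division ring $\cD$ containing $kG$.
\end{enumerate}
\end{mainthm}

Item (1) with $H=G$ is the main theorem of \cite{TD26}, of which we thus obtain an independent proof. Item (1) for general $H$ could also be deduced from \cite{TD26} and \cite{BFS}. What is new in Theorem~\ref{B} is the generality of the coefficients.

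\begin{mainthm}\label{C}
Let $G$ satisfy $(*)$ and let $(\Gamma_i)$ be a Farber sequence in $G$.
\begin{enumerate}
\item For every free cocompact $G$-CW complex $X$, the classifying map $\Gamma_i\backslash X\to B\Gamma_i$ factors up to homotopy through a finite simplicial complex with $o([G:\Gamma_i])$ simplices.
\item If $G$ is of type $FP_n$, then, uniformly over all fields $k$,
\[
\lim_{i\to\infty}\frac{\dim_kH_n(\Gamma_i;k)}{[G:\Gamma_i]}=0 .
\]
\item If $G$ is of type $FP_{n+1}$, then
\[
\lim_{i\to\infty}\frac{\log|\tors H_n(\Gamma_i;\Z)|}{[G:\Gamma_i]}=0 .
\]
\end{enumerate}
\end{mainthm}

This answers \cite[Question~1.5]{Us} positively, and without the assumption of virtual torsion-freeness made there.

\begin{mainthm}\label{D}
Let $G$ be a sofic group that satisfies $(*)$ and has a finite classifying space. Then $\rho^{(2)}(G)=0$.

In particular, the universal cover of a closed aspherical manifold has vanishing $L^2$-torsion if the fundamental group is sofic and has an infinite amenable normal subgroup.
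\end{mainthm}

Soficity is used only in Lemma~\ref{lem:det}.

\subsection*{Method}

In Section~\ref{sec:structure} we label the vertices of any cocompact piece of $EG$, after subdivision, by amenable subgroups that have large intersection over each simplex. The dichotomy used there is inspired by the structure theory of \cite{TD20}. Theorems \ref{A} and \ref{B} follow quickly. In Section~\ref{sec:collapse} we collapse vertices along F{\o}lner sets of these subgroups, which produces simplicial maps with very small image. Theorem~\ref{C} then follows from the principle, used in \cite{Sa,LLMSU}, that a homotopy retract of a small complex has small homology. In Section~\ref{sec:torsion} we prove a version of this principle for $L^2$-torsion by means of a Schur complement. It requires no bound on the norms of the retraction or the homotopy.

\section{Large amenable subgroups along simplices}\label{sec:structure}

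\subsection{Means}

The product of means $m$ on $T$ and $m'$ on $T'$ is defined by
\[
(m\otimes m')(B)=\int m'(\{y:(x,y)\in B\})\,dm(x).
\]
If $m$ and $m'$ are invariant under groups $L$ and $L'$, then $m\otimes m'$ is invariant under $L\times L'$. If $m$ is diffuse, then almost every tuple for the iterated product $m^{\otimes r}$ has distinct entries. We will only ever intersect finitely many sets of full mass.

The next two lemmas are well known. The first goes back to Rosenblatt; see \cite[\S4]{TD20}.

\begin{lemma}\label{lem:stab}
If a nonamenable group $L$ acts on a set $T$ preserving a mean $\nu$, then the stabilizer $L_t$ is nonamenable for $\nu$-almost every $t$.
\end{lemma}

\begin{proof}
Let $T'$ be the invariant set of points with amenable stabilizer. For one point $t$ in each orbit in $T'$, choose a left-invariant mean $m_t$ on $L_t$, regard it as a mean on $L$, and put $m_{gt}=gm_t$. This is well defined. If $\nu(T')>0$, then $\nu(T')^{-1}\int_{T'}m_t\,d\nu(t)$ is a left-invariant mean on $L$, a contradiction.
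\end{proof}

\begin{lemma}\label{lem:index}
A finite-index subgroup $H_0$ of an inner amenable group $H$ is inner amenable.
\end{lemma}

\begin{proof}
Let $m$ be a diffuse conjugation-invariant mean on $H$. The image $m'$ of $m\otimes m$ under $(x,y)\mapsto x^{-1}y$ is again diffuse and conjugation-invariant. Moreover $m'(H_0)=\sum_{C\in H/H_0}m(C)^2>0$. Restrict $m'$ to $H_0$ and normalize.
\end{proof}

\subsection{The labelling}

We use Milnor's model $E$ of $EG$. Its vertex set is $G\times\{1,2,\dots\}$, and we call $j$ the \emph{colour} of $(g,j)$. Its simplices are the nonempty finite sets of vertices with distinct colours. We give $E$ the CW topology. Every finite subcomplex lies in a cone, so $E$ is contractible.

The group $G$ acts by left multiplication on the first coordinate. It acts freely on simplices, and \emph{distinct faces of a simplex lie in distinct orbits}, because they have different sets of colours. We orient simplices by increasing colour.

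Every free $G$-CW complex has a $G$-map to $E$, unique up to $G$-homotopy. If the complex is cocompact, the image lies in a cocompact $G$-subcomplex.

\begin{proposition}\label{prop:label}
Let $G$ satisfy $(*)$, let $Y\subset E$ be a cocompact $G$-subcomplex, and let $N\ge1$. There are finitely generated subgroups $A_\sigma\le G$, indexed by the simplices of $Y$, such that
\begin{itemize}
\item $A_{g\sigma}=gA_\sigma g^{-1}$ and $|A_\sigma|\ge N$ for all $g$ and $\sigma$;
\item $\langle A_{\sigma_0},\dots,A_{\sigma_p}\rangle$ is amenable for every chain $\sigma_0\subset\dots\subset\sigma_p$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix representatives for the finitely many orbits of simplices of $Y$. Call a tuple of elements of $H$ nonamenable if it generates a nonamenable subgroup.

\medskip
\noindent\textbf{Case 1.} \emph{For some $r\ge1$ and some finite-index subgroup $H_1\le H$, there is a mean $\nu$ on $H^r$ that is invariant under simultaneous conjugation by $H_1$ and gives positive mass to the nonamenable tuples.}

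Let $\cF$ be the family of nonamenable subgroups $L\le G$ with $[L:L\cap H]<\infty$. Since $H$ is commensurated, $\cF$ is invariant under conjugation by $G$. We claim:
\begin{equation}\label{eq:commute}
\text{for all $L_1,\dots,L_q\in\cF$ ($q\ge0$) there is $L\in\cF$ with $L_i\cap C_G(L)\in\cF$ for all $i$.}
\end{equation}
Indeed, each $L_i\cap H_1$ is nonamenable and preserves $\nu$. By Lemma~\ref{lem:stab}, there is a nonamenable tuple whose stabilizer in each $L_i\cap H_1$ is nonamenable. Let $L\le H$ be the group generated by this tuple. Then $L_i\cap C_G(L)$ is a nonamenable subgroup of $L_i$, so it belongs to $\cF$. This proves \eqref{eq:commute}.

Consider pairs $(\sigma,j)$, where $\sigma$ is a simplex of $Y$ and $1\le j\le N$. Say that $(\tau,l)$ \emph{precedes} $(\sigma,j)$ if $\tau\subsetneq\sigma$, or if $\tau=\sigma$ and $l<j$. We construct groups $L_{\sigma,j}\in\cF$ with $L_{g\sigma,j}=gL_{\sigma,j}g^{-1}$ such that
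\begin{equation}\label{eq:prec}
[L_{\tau,l},L_{\sigma,j}]=1\quad\text{whenever $(\tau,l)$ precedes $(\sigma,j)$.}
\end{equation}
Treat the finitely many orbits of pairs one at a time, ordered first by $\dim\sigma$ and then by $j$. When we reach a representative $(\sigma,j)$, its finitely many predecessors $(\tau,l)$ have already been assigned groups. Apply \eqref{eq:commute} to these groups to obtain $L$. For all $g\in G$, put $L_{g\sigma,j}=gLg^{-1}$, and for each predecessor $(\tau,l)$ replace $L_{g\tau,l}$ by its subgroup
\[
g\bigl(L_{\tau,l}\cap C_G(L)\bigr)g^{-1}\in\cF .
\]
This is well defined, because $G$ acts freely on pairs and the predecessors of $(\sigma,j)$ lie in distinct orbits. Now \eqref{eq:prec} holds for the pairs in the orbit of $(\sigma,j)$. Passing to subgroups preserves the commutation relations obtained earlier. So after finitely many steps \eqref{eq:prec} holds for all pairs.

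The groups $L_{\sigma,j}$ are infinite. For each representative $\sigma$ we can therefore choose distinct elements $a_{\sigma,j}\in L_{\sigma,j}$, $1\le j\le N$. Put $A_{g\sigma}=g\langle a_{\sigma,1},\dots,a_{\sigma,N}\rangle g^{-1}$. By \eqref{eq:prec}, the groups along any chain generate an abelian group.

\medskip
\noindent\textbf{Case 2.} \emph{There is no mean as in Case 1.}

Choose a finite set $S\subset G$ containing $1$ and an integer $c$ such that all vertices of the representative simplices lie in $S\times\{1,\dots,c\}$. Put
\[
H_0=\bigcap_{s\in S}s^{-1}Hs,\qquad H_1=\bigcap_{s\in S}sH_0s^{-1}.
\]
Both are finite-index subgroups of $H$. By Lemma~\ref{lem:index}, $H_0$ has a diffuse conjugation-invariant mean $m$. Let $\mu=m^{\otimes cN}$, a mean on the set of arrays $\mathbf h=(h_{i,j})_{i\le c,\,j\le N}$ with entries in $H_0$. It is invariant under conjugating each entry \emph{separately} by an element of $H_0$.

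For a representative simplex $\sigma=\{(s_0,i_0),\dots,(s_p,i_p)\}$, define
\[
\theta_\sigma(\mathbf h)=\bigl(s_l\,h_{i_l,j}\,s_l^{-1}\bigr)_{0\le l\le p,\ 1\le j\le N}\in H^{(p+1)N}.
\]
Let $g\in H_1$. Since the colours $i_l$ are distinct, conjugating $\theta_\sigma(\mathbf h)$ by $g$ amounts to conjugating row $i_l$ of $\mathbf h$ by $s_l^{-1}gs_l\in H_0$, for each $l$. Hence $(\theta_\sigma)_*\mu$ is invariant under simultaneous conjugation by $H_1$. As we are in Case 2, $\theta_\sigma(\mathbf h)$ generates an amenable group for $\mu$-almost every $\mathbf h$.

Choose an array $\mathbf h$ with distinct entries for which this holds for every representative $\sigma$. For an arbitrary simplex $\sigma$ of $Y$, put
\[
A_\sigma=\langle\, g h_{i,j}g^{-1}:(g,i)\in\sigma,\ 1\le j\le N\,\rangle .
\]
This family is equivariant, so all its members are amenable. Each has at least $N$ elements. The groups along a chain $\sigma_0\subset\dots\subset\sigma_p$ generate $A_{\sigma_p}$.
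\end{proof}

Let $W$ be the second barycentric subdivision of $Y$. A vertex of $W$ is a chain of simplices of $Y$, and a simplex of $W$ is a nested family of such chains. The vertices of a simplex of $W$ are chains of different lengths, so they lie in different $G$-orbits. Choose representatives $w_1,\dots,w_t$ of the vertex orbits. The map $gw_j\mapsto(g,j)$ then identifies $W$ with a cocompact $G$-subcomplex of $E$, and we use this identification from now on.

Write $d=\dim W$, and let $\Sigma$ be a set of representatives for the orbits of simplices of $W$. Note that $W$, $d$ and $\Sigma$ do not depend on $N$.

\begin{corollary}\label{cor:K}
For every $N$ there are amenable subgroups $K_w\le G$, indexed by the vertices of $W$, such that $K_{gw}=gK_wg^{-1}$ and such that, for every simplex $\sigma$ of $W$, the group $K_\sigma=\bigcap_{w\in\sigma}K_w$ is finitely generated and has at least $N$ elements.
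\end{corollary}

\begin{proof}
For a chain $w=\{\sigma_0\subset\dots\subset\sigma_p\}$, put $K_w=\langle A_{\sigma_0},\dots,A_{\sigma_p}\rangle$. The intersection over a nested family of chains is the group of the shortest chain.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}

\begin{proof}[Proof of Theorem~\ref{A}]
Map $X$ to a cocompact $G$-subcomplex $Y\subset E$, which is $G$-homeomorphic to its subdivision $W$. Apply Corollary~\ref{cor:K} with $N>|\Sigma|/\varepsilon$. Define $\pi(gw_j)=gK_{w_j}$. Let $Z$ be the simplicial complex with vertex set $\bigsqcup_jG/K_{w_j}$ whose simplices are the sets $\pi(\sigma)$, for $\sigma$ a simplex of $W$. Then $\pi\colon W\to Z$ is a simplicial $G$-map.

The vertices of $\pi(\sigma)$ lie in distinct orbits. So the stabilizer of $\pi(\sigma)$ fixes it pointwise and equals $K_\sigma$. There are at most $|\Sigma|$ orbits of simplices in $Z$, so the sum in the theorem is at most $|\Sigma|/N<\varepsilon$.
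\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $V$ be a finitely generated submodule of $H_n(G;M)=H_n(M\otimes_{\Z G}C_*(E))$. It lies in the image of $H_n(M\otimes_{\Z G}C_*(Y))$ for some cocompact $G$-subcomplex $Y\subset E$. Given $0<\varepsilon<1$, take $Y\to Z$ as in Theorem~\ref{A}. All cell stabilizers of $Z$ are nontrivial, since $\varepsilon<1$.

The inclusion of $Y$ factors as $Y\to Z\times E\to E$. Hence $V$ is a subquotient of
\[
H_n^G(Z;M)=H_n\bigl(M\otimes_{\Z G}C_*(Z\times E)\bigr).
\]
The skeleta of $Z$ give a spectral sequence of $R$-modules \cite[VII.7]{Br}
\[
E^1_{pq}=\bigoplus_{\sigma\in G\backslash\{p\text{-cells}\}}H_q(G_\sigma;M)\ \Longrightarrow\ H^G_{p+q}(Z;M).
\]
By additivity, $\dim V\le\sum_\sigma c/|G_\sigma|\le c\varepsilon$. As $\varepsilon$ and $V$ were arbitrary, $\dim H_n(G;M)=0$.

For (1), take $R=M=\mathcal NG$, the group von Neumann algebra, with L\"uck's dimension function \cite[Theorem~6.7]{Lu02}. For $A\le G$ we have $\dim H_q(A;\mathcal NG)=\beta_q^{(2)}(A)$ and $\beta_0^{(2)}(A)=1/|A|$ \cite[Theorem~6.54]{Lu02}. If $A$ is amenable, then $\beta_q^{(2)}(A)=0$ for $q>0$ \cite{CG}. So the hypothesis holds with $c=1$.

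For (2), take $R=M=\cD$ with the usual dimension, and let $A\le G$ be nontrivial and amenable. The ring $kA$ is a domain, so it is an Ore domain by Tamari's theorem \cite{Ta}. Its division ring of fractions embeds in $\cD$, so $\cD$ is flat over $kA$. Thus $H_q(A;\cD)=0$ for $q>0$. Also $H_0(A;\cD)=0$, because $a-1$ is invertible in $\cD$ for $a\in A\setminus\{1\}$. So the hypothesis holds with $c=0$.
\end{proof}

\section{Collapsing maps and homology growth}\label{sec:collapse}

Fix $Y$, $W$, $d$ and $\Sigma$ as in Section~\ref{sec:structure}. Any colour-preserving map from the vertices of $W$ to those of $E$ is simplicial, and it preserves the dimension and orientation of each simplex. Let $\Omega=[0,1]^G$, with the action $(g\omega)(x)=\omega(g^{-1}x)$. The next proof uses the familiar device of selecting the point with the least random label, as in \cite{Bro}.

\begin{lemma}\label{lem:collapse}
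For every $\delta>0$ there are finite sets $\Phi,Q\subset G$ and colour-preserving simplicial maps $f_\omega\colon W\to E$, for $\omega\in\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $f_{g\omega}(gw)=gf_\omega(w)$ for all $g$, $\omega$ and $w$.
\item[(b)] The vertex $f_\omega(g,j)$ lies in $g\Phi\times\{j\}$ and is a Borel function of $\omega|_{g\Phi}$.
\item[(c)] For a simplex $\sigma$ of $W$, put
\[
u_\omega(\sigma)=\frac1{\#\{\text{simplices $\sigma'$ of $W$}:f_\omega(\sigma')=f_\omega(\sigma)\}} .
\]
If $\omega$ is a random element of $\Omega$ whose coordinates in $Q$ are independent and uniform, then $\EE\,u_\omega(\sigma)\le\delta$ for all $\sigma\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $N\ge2/\delta$, put $\eta=\delta/(2N(d+1))$, and take the groups $K_w$ of Corollary~\ref{cor:K}. For each $\sigma\in\Sigma$ choose an $N$-element set $\Lambda_\sigma\subset K_\sigma$. If $(s,j)$ is a vertex of $\sigma$ and $x\in\Lambda_\sigma$, then $s^{-1}xs\in K_{(1,j)}$. Since $K_{(1,j)}$ is amenable, it contains a nonempty finite set $\Phi_j$ such that, for all these finitely many $s$ and $x$,
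\begin{equation}\label{eq:folner}
|xs\Phi_j\mathbin{\triangle}s\Phi_j|=|s^{-1}xs\Phi_j\mathbin{\triangle}\Phi_j|\le\eta|\Phi_j| .
\end{equation}
Let $\Phi=\bigcup_j\Phi_j$, and let $Q$ be the union of all the sets $s\Phi_j$ and $xs\Phi_j$ that occur in \eqref{eq:folner}.

Order each $\Phi_j$. Define $f_\omega(g,j)=(g\varphi,j)$, where $\varphi$ is the first element of $\Phi_j$ that minimizes $\omega(g\varphi)$. Properties (a) and (b) are immediate, and (b) shows that $f_\omega$ has finite fibres.

Let $\omega$ be as in (c). Its values on $Q$ are almost surely distinct. Let $\sigma\in\Sigma$, $(s,j)\in\sigma$ and $x\in\Lambda_\sigma$. We have $f_\omega(xs,j)=f_\omega(s,j)$ unless the minimum of $\omega$ on $xs\Phi_j\cup s\Phi_j$ is attained in the symmetric difference. By \eqref{eq:folner}, this has probability at most $\eta$. So, outside an event of probability at most $N(d+1)\eta=\delta/2$, the $N$ distinct simplices $x\sigma$, $x\in\Lambda_\sigma$, all have image $f_\omega(\sigma)$. Therefore $\EE\,u_\omega(\sigma)\le1/N+\delta/2\le\delta$.
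\end{proof}

\begin{proposition}\label{prop:small}
Let $(\Gamma_i)$ be a Farber sequence. There are $\Gamma_i$-equivariant colour-preserving simplicial maps $f_i\colon W\to E$ such that the complex $D_i=\Gamma_i\backslash f_i(W)$ has $o([G:\Gamma_i])$ cells.
\end{proposition}

\begin{proof}
Choose $f_i$ to minimize the number $n_i$ of cells of $D_i$. Fix $\delta>0$ and apply Lemma~\ref{lem:collapse}. Give the points of $\Gamma_i\backslash G$ independent uniform labels, and let $\omega\in\Omega$ be the pullback of this labelling. By (a), $f_\omega$ is $\Gamma_i$-equivariant.

Since $\Gamma_i$ acts freely on the simplices of $E$, the induced map on $\Gamma_i$-orbits of simplices has the same fibre sizes as $f_\omega$. The number of cells of $\Gamma_i\backslash f_\omega(W)$ is therefore
\[
\sum_{\sigma\in\Sigma}\ \sum_{\Gamma_ig\in\Gamma_i\backslash G}u_\omega(g\sigma)
=\sum_{\sigma\in\Sigma}\ \sum_{\Gamma_ig\in\Gamma_i\backslash G}u_{g^{-1}\omega}(\sigma).
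\]
If the cosets $\Gamma_igq$, $q\in Q$, are distinct, then (c) applies to $g^{-1}\omega$. By the Farber condition, this holds for a proportion $1-o(1)$ of the cosets $\Gamma_ig$. The remaining terms are at most $1$. Taking expectations gives $\limsup_in_i/[G:\Gamma_i]\le|\Sigma|\delta$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
(1) Choose $Y$ to contain the image of a $G$-map $X\to E$. The composite $X\to Y\cong W\to f_i(W)\subset E$ is $\Gamma_i$-equivariant. So it descends to a classifying map $\Gamma_i\backslash X\to\Gamma_i\backslash E=B\Gamma_i$, which factors through $D_i$. Because of the colours, the cells of $D_i$ are embedded simplices, of dimension at most $d$. Barycentric subdivision makes $D_i$ a simplicial complex and multiplies the number of cells by at most a constant depending on $d$.

(2) and (3). Suppose that $G$ is of type $FP_r$. Take a free $\Z G$-resolution $P$ of $\Z$ whose truncation $P_{\le r}$ is finitely generated, and an augmentation-preserving $\Z G$-chain map $P\to C_*(E)$. This map sends $P_{\le r}$ into $C_*(Y)$ for some cocompact $Y$. Composing with subdivision and with $f_i$ gives $\Z\Gamma_i$-chain maps
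\[
P_{\le r}\longrightarrow C_*(f_i(W))\longrightarrow C_*(E).
\]
By the comparison theorem for resolutions, the composite extends to a $\Z\Gamma_i$-chain homotopy equivalence $P\to C_*(E)$. So for $k$ a field or $\Z$, the composite
\[
H_n(k\otimes_{\Z\Gamma_i}P_{\le r})\longrightarrow H_n(D_i;k)\longrightarrow H_n(\Gamma_i;k)
\]
is surjective for $n=r$ and bijective for $n<r$.

Taking $r=n$ gives $\dim_kH_n(\Gamma_i;k)\le n_i$ for every field $k$, where $n_i=o([G:\Gamma_i])$ is the number of cells of $D_i$. This proves (2).

Taking $r=n+1$ shows that $H_n(\Gamma_i;\Z)$ embeds in $H_n(D_i;\Z)$, and hence in the cokernel of the boundary matrix $\partial_{n+1}$ of $D_i$. We now use the standard estimate of Gabber and Soul\'e. Let $t\le n_i$ be the rank of this matrix. The torsion subgroup of its cokernel has order equal to the greatest common divisor of its $t\times t$ minors. Each column has exactly $n+2$ nonzero entries, all $\pm1$. By Hadamard's inequality, each such minor has absolute value at most $(n+2)^{t/2}$. Thus
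\[
\log|\tors H_n(\Gamma_i;\Z)|\le\tfrac12\,n_i\log(n+2),
\]
which proves (3).
\end{proof}

\section{\texorpdfstring{$L^2$}{L2}-torsion}\label{sec:torsion}

\subsection{Determinants}

Give $\Omega=[0,1]^G$ the product of Lebesgue measures. Let $I=G\times J$ with $J$ finite. Let $\cM$ be the algebra of essentially bounded measurable fields $a=(a_\omega)_{\omega\in\Omega}$ of operators on $\ell^2(I)$ that satisfy $a_{g\omega}=ga_\omega g^{-1}$. It is a finite von Neumann algebra, namely a matrix algebra over $L^\infty(\Omega)\rtimes G$, with trace
\[
\tr(a)=\sum_{j\in J}\EE\,a_\omega\bigl((1,j),(1,j)\bigr).
\]
By a \emph{module} we mean the range of a projection in $\cM$. Taking $J$ large enough and extending by zero, we regard maps between the modules below as elements of $\cM$, or as operators affiliated with $\cM$. If $\mu_a$ is the spectral measure of $|a|$ with respect to $\tr$, put
\[
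\ld(a)=\int_{(0,\infty)}\log t\,d\mu_a(t).
\]
This is the logarithm of the Fuglede--Kadison determinant with the kernel ignored, as in \cite[\S3.2]{Lu02}. For a constant field given by a matrix over $\Z G$, it agrees with the same quantity computed over $\mathcal NG$.

Call $a\in\cM$ \emph{local} if
\begin{itemize}
\item each entry $a_\omega(x,y)$ is a bounded, \emph{integer-valued} Borel function of finitely many coordinates of $\omega$, and
\item the entries vanish identically outside finitely many $G$-orbits of pairs $(x,y)$.
\end{itemize}
Local operators are closed under sums, products and adjoints. The next lemma is a case of the measure-theoretic determinant conjecture of \cite{LSW}, and is due to Elek--Szab\'o \cite{ES} and Elek--Lippner \cite{EL}. We include the short proof.

\begin{lemma}\label{lem:det}
If $G$ is sofic and $a$ is local, then $\ld(a)\ge0$.
\end{lemma}

\begin{proof}
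Soficity provides finite sets $V_i$ and permutations $v\mapsto v\cdot g$ of $V_i$, for $g\in G$, with the following property. For fixed $g$ and $g'$, a proportion $1-o(1)$ of the points $v$ satisfy $(v\cdot g)\cdot g'=v\cdot(gg')$, and also $v\cdot g\ne v\cdot g'$ if $g\ne g'$.

Choose independent uniform labels $\xi(v)$, $v\in V_i$, and put $\omega_v(g)=\xi(v\cdot g)$. Let $a_i$ be the random integer matrix that sends the basis vector $e_{v,j}$ of $\Z^{V_i\times J}$ to
\[
\sum_{(g,l)\in I}a_{\omega_v}\bigl((g,l),(1,j)\bigr)\,e_{v\cdot g,\,l}.
\]
The absolute row and column sums of the $a_i$ are uniformly bounded, hence so are their norms. Fix $p\geq0$. By locality, for a proportion $1-o(1)$ of the points $v$, the diagonal entry of $(a_i^*a_i)^p$ at $(v,j)$ has the same distribution as that of $(a_\omega^*a_\omega)^p$ at $(1,j)$. Let $\nu_i$ be the expected eigenvalue counting measure of $a_i^*a_i$, divided by $|V_i|$. It follows that the $\nu_i$ are supported in a common compact interval and converge weakly to the spectral measure $\nu$ of $a^*a$.

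Let $\phi(t)=\log t$ for $t>0$ and $\phi(0)=0$. The product of the nonzero eigenvalues of $a_i^*a_i$ is a positive integer, so $\int\phi\,d\nu_i\ge0$. The function $\phi$ is upper semicontinuous and bounded above on the interval. Hence $2\ld(a)=\int\phi\,d\nu\ge\limsup_i\int\phi\,d\nu_i\ge0$.
\end{proof}

We use the following theorem of Haagerup and Schultz \cite[\S2]{HS}. The operators $a$ affiliated with a finite von Neumann algebra $\cM$ that satisfy $\int\log^+t\,d\mu_a(t)<\infty$ form an algebra $\cM^\Delta$, and the Fuglede--Kadison determinant is multiplicative on it.

Call a map between two modules \emph{invertible} if it lies in $\cM^\Delta$ and has an inverse, as a map between these modules, that also lies in $\cM^\Delta$. Then $\ld$ is finite on invertible maps, and the following rules hold.
\begin{enumerate}
\item[(R1)] If $a$ and $b$ are invertible and composable, then $\ld(ab)=\ld(a)+\ld(b)$.
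\item[(R2)] A block triangular map with entries in $\cM^\Delta$ and invertible diagonal blocks is invertible, and its $\ld$ is the sum of those of the diagonal blocks.
\item[(R3)] A bounded map $a$ with $\ld(a)>-\infty$ induces an invertible map $(\ker a)^\perp\to\overline{\operatorname{im}}\,a$ with the same $\ld$.
\end{enumerate}
For (R1), identify the modules unitarily by polar decomposition and apply multiplicativity. For (R2), write the map as a block diagonal map times elementary block matrices. An elementary matrix $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ is conjugate to its square, so its $\ld$ is zero by (R1). Rule (R3) follows from polar decomposition, since the hypothesis says that $\log^+(1/t)$ is $\mu_a$-integrable on $(0,\infty)$.

\subsection{Proof of Theorem \ref{D}}

Let $P$ be the cellular chain complex of the universal cover of a finite classifying space of $G$. It is a finite free $\Z G$-resolution of $\Z$. Let $(C,\partial)$ be its $\ell^2$-completion, regarded as a constant field over $\Omega$. By Theorem~\ref{B}, $\ker\partial_n=\overline{\operatorname{im}}\,\partial_{n+1}$ for all $n$. By Lemma~\ref{lem:det}, each $\ld(\partial_n)$ is finite. By definition \cite[\S3.3--3.4]{Lu02},
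\[
\rho:=\rho^{(2)}(G)=\sum_{n\ge0}(-1)^n\ld(\partial_{n+1}).
\]

Choose augmentation-preserving $\Z G$-chain maps $P\to C_*(E)$ and $\psi\colon C_*(E)\to P$. The first has image in $C_*(Y)$ for some cocompact $Y$. This fixes $W$, $d$ and $\Sigma$. Let $\delta>0$ and take the maps $f_\omega$ of Lemma~\ref{lem:collapse}. We will show that $|\rho|\le2(d+1)|\Sigma|\delta$.

\medskip
\noindent\emph{Step 1: a small random complex.}
Let $(D_\omega,b_\omega)$ be the $\ell^2$-chain complex of $f_\omega(W)$. By Lemma~\ref{lem:collapse}(b), all the $f_\omega(W)$ lie in one cocompact $G$-subcomplex $W'\subset E$. Moreover, whether a given simplex of $W'$ belongs to $f_\omega(W)$ depends on finitely many coordinates of $\omega$. So $D=(D_\omega)$ is a module, and both the projection $1_D$ and the differential $b$ are local.

Let $\Sigma'$ represent the orbits of simplices of $W'$. Using Lemma~\ref{lem:collapse}(a) and the invariance of the measure on $\Omega$, we get
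\begin{align*}
\tr(1_D)=\sum_{\tau\in\Sigma'}\mathbb P\bigl(\tau\in f_\omega(W)\bigr)
&=\sum_{\tau\in\Sigma'}\sum_{\sigma\in\Sigma}\sum_{g\in G}\EE\bigl[u_\omega(g\sigma)\,\mathbf 1_{f_\omega(g\sigma)=\tau}\bigr]\\
&=\sum_{\sigma\in\Sigma}\sum_{\tau\in\Sigma'}\sum_{g\in G}\EE\bigl[u_\omega(\sigma)\,\mathbf 1_{f_\omega(\sigma)=g^{-1}\tau}\bigr]
=\sum_{\sigma\in\Sigma}\EE\,u_\omega(\sigma)\le|\Sigma|\delta .
\end{align*}
Put $a=b^*b$. Each column of $b$ has at most $d+1$ nonzero entries, all $\pm1$. Hence
\begin{equation}\label{eq:trace}
\tr(a)\le(d+1)|\Sigma|\delta .
\end{equation}

\medskip
\noindent\emph{Step 2: $C$ is a homotopy retract of $D$ through local maps.}
Let $F_\omega$ be the composite $P\to C_*(Y)\to C_*(W)\to C_*(f_\omega(W))$. It defines a local chain map $F\colon C\to D$. The restriction of $\psi$ defines a local chain map $\psi\colon D\to C$. We construct a local map $h\colon C\to C$ of degree $1$ with
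\begin{equation}\label{eq:homotopy}
\partial h+h\partial=1-\psi F .
\end{equation}
Suppose that $h$ has been constructed below degree $n$, and let $e$ be an element of the $\Z G$-basis of $P_n$. Then $z_\omega=(1-\psi F_\omega-h_\omega\partial)e$ is a cycle in $P_n$, of augmentation zero if $n=0$. It takes finitely many values and depends on finitely many coordinates of $\omega$. For each value choose a preimage under $\partial$ in $P_{n+1}$, and let $h_\omega(e)$ be the chosen preimage of $z_\omega$. Extend by $h_\omega(ge)=g\,h_{g^{-1}\omega}(e)$. The resulting map is local and satisfies \eqref{eq:homotopy} in degree $n$.

\medskip
\noindent\emph{Step 3: maps with determinants $\pm\rho$.}
Let $D'=(\ker b)^\perp=(\ker a)^\perp\subset D$. By Lemma~\ref{lem:det} and (R3), $a$ is invertible on $D'$. Write $a^{-1}$ for its inverse there. The image of $b^*$ lies in $D'$, and $ba^{-1}b^*b=b$. Define
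\[
\gamma=h+\psi a^{-1}b^*F\in\cM^\Delta ,
\]
a map $C\to C$ of degree $1$. Since $F$ and $\psi$ are chain maps, \eqref{eq:homotopy} gives
\begin{equation}\label{eq:geninv}
\partial\gamma\partial=(1-\psi F)\partial+\psi\,ba^{-1}b^*b\,F=\partial-\psi F\partial+\psi bF=\partial .
\end{equation}

Let $B_n=\ker\partial_n$, and let $B_n^\perp$ be its orthogonal complement in $C_n$. By (R3), $\partial_{n+1}\colon B_{n+1}^\perp\to B_n$ is invertible. By \eqref{eq:geninv}, the component $B_n\to B_{n+1}^\perp$ of $\gamma$ is its inverse.

Put $V_n=B_n\oplus B_{n+1}^\perp$, so that $C=\bigoplus_{n\geq0}V_n$. The map $\partial$ preserves each $V_n$. The other components of $\gamma$ on $V_n$ are $B_n\to B_{n+1}\subset V_{n+1}$ and $B_{n+1}^\perp\to C_{n+2}\subset V_{n+1}\oplus V_{n+2}$. So $\partial+\gamma$ is block triangular for this decomposition. Its diagonal block on $V_n$ exchanges the two summands by $\partial_{n+1}$ and $\partial_{n+1}^{-1}$.

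Let $U\colon C_{\od}\to C_{\ev}$ and $U'\colon C_{\ev}\to C_{\od}$ be the restrictions of $\partial+\gamma$. The $n$th diagonal block of $U$ is $\partial_{n+1}$ for even $n$ and $\partial_{n+1}^{-1}$ for odd $n$. For $U'$ it is the other way round. By (R1) and (R2), both maps are invertible, and
\[
\ld(U)=\rho,\qquad \ld(U')=-\rho .
\]

\medskip
\noindent\emph{Step 4: clearing the denominator $a^{-1}$.}
Consider the map
\[
T=\begin{pmatrix}\partial+h&\psi a\\ b^*F&-a^2\end{pmatrix}\colon\ C_{\od}\oplus D_{\ev}\longrightarrow C_{\ev}\oplus D_{\ev}.
\]
It is local, so $\ld(T)\ge0$ by Lemma~\ref{lem:det}. It vanishes on $0\oplus(D_{\ev}\cap\ker a)$, and its image lies in $C_{\ev}\oplus D'_{\ev}$. So $\ld(T)$ is unchanged if we regard $T$ as a map $C_{\od}\oplus D'_{\ev}\to C_{\ev}\oplus D'_{\ev}$. As such it factors as
\[
T=\begin{pmatrix}1&-\psi a^{-1}\\0&1\end{pmatrix}
\begin{pmatrix}U&0\\0&-a^2\end{pmatrix}
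\begin{pmatrix}1&0\\-a^{-2}b^*F&1\end{pmatrix}.
\]
Using (R1), (R2) and $\log t\le t$, we obtain
\[
0\le\ld(T)=\rho+2\ld\bigl(a|_{D'_{\ev}}\bigr)\le\rho+2\tr(a).
\]
The same argument with even and odd exchanged, and $U'$ in place of $U$, gives $0\le-\rho+2\tr(a)$. By \eqref{eq:trace},
\[
|\rho|\le2\tr(a)\le2(d+1)|\Sigma|\delta .
\]
Since $d$ and $\Sigma$ do not depend on $\delta$, we conclude that $\rho=0$. \qed

\end{document}
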